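\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\title{The Bernoulli property of dissipative harmonic models on countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

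\begin{document}

\begin{abstract}
We use the toppling of a dissipative abelian sandpile to show that the algebraic action defined by a dissipative Laplacian of degree at least two is isomorphic to a Bernoulli shift, and we compute the entropy of the base. The acting group may be any countably infinite group; it need not be amenable, sofic or orderable. For coefficients of mixed sign the conclusion can fail, but we show that every expansive principal algebraic action is a direct factor of a Bernoulli shift whose base has finite entropy.
\end{abstract}

\keywords{abelian sandpile, algebraic action, Bernoulli shift, cycle popping, harmonic model, lopsided polynomial, spanning forest.}

\subjclass[2020]{37A35, 37A15, 60K35.}

\maketitle

\section{Introduction}\label{sec:intro}

A basic question about a measure-preserving action is whether it is an independent process in disguise. For actions by automorphisms of compact groups, the answer is well understood when the acting group is $\Z^d$. Ergodic automorphisms of tori are Bernoulli \cite{Katznelson}, and so are all algebraic $\Z^d$-actions of completely positive entropy \cite{RudolphSchmidt}. These results rest on Ornstein theory, which extends to amenable groups \cite{OW} but not beyond them. Over a general group, even a free factor of a Bernoulli shift can fail to be Bernoulli \cite{Popa}. It has therefore been an open problem to decide which algebraic actions of non-amenable groups are Bernoulli; see \cite{LindSchmidt,HayesHarmonic} and the survey \cite{BowenSurvey}. We solve this problem for the dissipative harmonic models, and we begin with the definitions needed to say so.

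Throughout, $\G$ is a countably infinite group with identity $e$. It acts on functions on $\G$ by $(\gamma x)_s=x_{\gamma^{-1}s}$. Isomorphism of actions always means measurable, measure-preserving isomorphism.

\begin{definition}[Bernoulli shift]
Let $(K,\nu)$ be a countable probability space of Shannon entropy $h<\infty$. We write $B_h$ for the action of $\G$ on $(K^\G,\nu^\G)$.
\end{definition}

The notation is justified by a theorem of Seward \cite{Seward}: for every countably infinite group, Bernoulli shifts whose bases have equal entropy are isomorphic. In particular, $B_a\times B_b\cong B_{a+b}$.

\begin{definition}[Principal algebraic action]
Let $\T=\R/\Z$. An element $f=\sum_u f_uu$ of $\Z\G$ acts on $\T^\G$ by $(fx)_s=\sum_u f_ux_{su}$. The \emph{principal algebraic action} of $f$ is the action of $\G$ on the compact group
\begin{align}
X_f=\{x\in\T^\G : fx=0\},
\end{align}
equipped with Haar measure.
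\end{definition}

This action is expansive if and only if $f$ is invertible in $\ell^1(\G)$ \cite{DeningerSchmidt}. The simplest reason for invertibility is a dominant coefficient.

\begin{definition}[Dissipative Laplacian]
We say that $f$ is \emph{lopsided} if $f=M-g$, where $M$ is a positive integer, $g_e=0$ and $\|g\|_1<M$. We call $\|g\|_1$ the \emph{degree} of $f$. If moreover $g_u\geq0$ for all $u$, then $f$ is a \emph{dissipative Laplacian} and $X_f$ is a \emph{dissipative harmonic model}.
\end{definition}

For lopsided $f$ we set
\begin{align}\label{eqn:h}
h(f)=\log M-\sum_{k\geq1}\frac{(g^k)_e}{kM^k}.
\end{align}
This is the logarithm of the Fuglede--Kadison determinant of $f$. When $\G$ is sofic, it is the sofic entropy of $X_f$ \cite{HayesDet}.

The closest earlier results concern lopsided elements that respect an order. Lind and Schmidt \cite{LindSchmidt} showed that $M-a-b$, with $M\geq3$, defines a Bernoulli action of the free group $\langle a,b\rangle$. Hayes \cite{HayesHarmonic} showed that many lopsided elements over left-orderable groups define factors of Bernoulli shifts. Li and Liu \cite{LiLiu} obtained an isomorphism, for coefficients of either sign, when the support of $g$ is positive in an invariant partial order on $\G$. In these isomorphism theorems the digits $0,\dots,M-1$ turn out to be independent, and the entropy is $\log M$. The order hypothesis excludes every $g$ whose support carries a cycle, and in particular every non-zero symmetric $g$. To our knowledge, the question was open even for
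\begin{align}\label{eqn:example}
f=5-a-a^{-1}-b-b^{-1}
\end{align}
over the free group. Our main result needs no hypothesis on the group.

\begin{theorem}\label{thrm:main}
Let $\G$ be a countably infinite group, and let $f\in\Z\G$ be a dissipative Laplacian of degree at least $2$. Then $X_f\cong B_{h(f)}$.
\end{theorem}

We take our starting point from Thompson's work on random walks on metabelian groups \cite{Thompson}. There, a polynomial with a dominant coefficient is read as the toppling rule of a dissipative sandpile, and toppling reduces any other polynomial to one with bounded coefficients. A polynomial without a dominant coefficient is handled by passing to a multiple that has one. We use both steps over an arbitrary group. Toppling gives normal forms with bounded digits for the points of $X_f$, as it does over $\Z^d$ in the work of Schmidt and Verbitskiy \cite{SV}. The burning bijection \cite{MajumdarDhar} turns these normal forms into spanning forests, and Wilson's cycle popping \cite{Wilson} relates forests to independent variables.

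Cycle popping is not an isomorphism, because it discards the popped cycles. To undo it one needs an auxiliary supply of randomness, together with an invariant random order on $\G$. The new point is that this supply can be found inside $X_f$. We undo the popping on a sparse set of sites at a time. Each step borrows very little entropy and returns it, and dissipation provides enough independent bits in the forest to make the first loan.

Passing to covers and multiples gives the following result for general coefficients, which we prove in Section \ref{sec:mixed}.

\begin{theorem}\label{thrm:mixed}
Let $\G$ be a countably infinite group and let $f\in\Z\G$.
\begin{enumerate}
\item If $f=M-g$ is lopsided of degree at least $2$, then $X_f\times B_a\cong B_{a+h(f)}$, where $a=h(M-\sum_u|g_u|u)$.
\item If $X_f$ is expansive, then there are an action $Z$ and a number $c<\infty$ with $X_f\times Z\cong B_c$.
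\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:amenable}
Every expansive principal algebraic action of an infinite, torsion-free, countable amenable group is Bernoulli.
\end{cor}

\textit{Remark.} The sign condition in Theorem \ref{thrm:main} cannot be dropped; we give a counterexample with torsion in Section \ref{sec:examples}. We do not decide whether $X_f$ itself is Bernoulli when $f$ has mixed signs and $\G$ is torsion-free and non-amenable. Nor do we treat the non-dissipative case $M=\|g\|_1$.

We first record a lemma that compares conditionally independent processes with Bernoulli shifts. We then construct the normal forms, prove the two theorems, and close with some examples.

\section{A comparison lemma for extensions of a free action}\label{sec:comparison}

We identify a factor of a probability-preserving action with its invariant $\sigma$-algebra. A \emph{process} is a family $\xi=(\xi_s)_{s\in\G}$ of countably valued random variables with $\xi_s(w)=\xi_e(s^{-1}w)$. We need two published results.

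\begin{itemize}
\item[(F1)] The full group of an ergodic probability-preserving action of a countable group contains an ergodic transformation \cite[Theorem 3.5]{Kechris}.
\item[(F2)] Let $T$ be a probability-preserving automorphism, and let $\cY$ be an ergodic factor. Let $(\zeta\circ T^i)_{i\in\Z}$ be finitely valued and conditionally independent given $\cY$. Then the factor generated by $\cY$ and this sequence is also generated by $\cY$ and an i.i.d.\ sequence $(\eta\circ T^i)_{i\in\Z}$ that is independent of $\cY$ and satisfies $H(\eta)=H(\zeta\mid\cY)$.
\end{itemize}

Statement (F2) is Thouvenot's relative isomorphism theorem, applied to a process that is trivially relatively very weak Bernoulli \cite{ThouvenotA,ThouvenotB}; see also \cite{Kieffer,Austin}. The device of applying such a theorem along the orbits of a single transformation is due to Stepin \cite{Stepin}, Bowen \cite{BowenOrnstein} and Seward \cite{Seward}.

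\begin{lemma}\label{lem:comparison}
Let $\cY_0$ be a factor on which $\G$ acts freely and ergodically. Let $\xi^1,\xi^2,\dots$ be a finite or infinite sequence of processes, and let $\cY_k$ be generated by $\cY_{k-1}$ and $\xi^k$. Suppose that, for each $k$, the variables $\xi^k_s$, $s\in\G$, are conditionally independent given $\cY_{k-1}$. Suppose also that
\begin{align}
h=\sum_kH(\xi^k_e\mid\cY_{k-1})<\infty.
\end{align}
Then $\bigvee_k\cY_k$ is generated by $\cY_0$ and an i.i.d.\ process of entropy $h$ that is independent of $\cY_0$. In particular, it is isomorphic to $\cY_0\times B_h$.
\end{lemma}

\begin{proof}
First consider one finitely valued process $\xi$. Let $Y$ be the space underlying $\cY_0$. By (F1), choose an ergodic $T$ in its full group; $T$ is aperiodic because $Y$ has no atoms. For $y\in Y$, define the successor $s'$ of $s\in\G$ by $s'^{-1}y=T(s^{-1}y)$. Freeness makes this well defined. It partitions $\G$ equivariantly into bi-infinite lines.

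The values of $\xi$ on the line through $e$ form a process over $(Y,T)$ to which (F2) applies. We obtain a variable $\eta_e$, which is a function of $y$ and these values. Define $\eta_s$ by equivariance. Given $y$, the values of $\eta$ on each line are i.i.d.\ with a fixed law, and they determine the values of $\xi$ on that line. Different lines are conditionally independent. Hence $\eta$ is i.i.d., is independent of $\cY_0$, and generates $\cY_1$ over $\cY_0$.

The factor $\cY_1$ is again free and ergodic, so the argument can be repeated. The i.i.d.\ processes obtained at successive stages are jointly independent, and their entropies add. This proves the lemma for sequences of finitely valued processes.

A process with values in $\{1,2,\dots\}$ can be revealed through the sequence of processes $1_{\{\xi_s=j\}}$, $j=1,2,\dots$. Conditional independence holds at each stage, and the conditional entropies add up by the chain rule. So the lemma holds for one countably valued process, and repeating this proves it in general.
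\end{proof}

\section{Dissipation and normal forms}\label{sec:normal}

In this section and the next, $f=M-g$ is a dissipative Laplacian. We write
\[
D=\|g\|_1\geq2,\qquad \delta=M-D\geq1.
\]

\subsection{Forests and stacks}\label{sec:stacks}

Let $\cA=\{0,\dots,M-1\}$. Declare $\delta$ of these symbols \emph{dead}. The other $D$ are \emph{live}, and for each $u$ we give $g_u$ of them the label $u$. A symbol placed at a vertex $s\in\G$ is an \emph{arrow}. A live arrow at $s$ with label $u$ has \emph{head} $su$.

Let $V\subseteq\G$. An arrow \emph{exits} $V$ if it is dead or its head is outside $V$. A configuration $\om\in\cA^V$ is a \emph{forest} on $V$ if, from every $s\in V$, following the arrows leads to an exiting arrow. The number of arrows followed, including the last, is the \emph{depth} of $s$. The \emph{killed walk} on $V$ follows an independent uniform arrow at each step, until it draws one that exits $V$.

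Place at every $s\in\G$ a stack $a_{s,1},a_{s,2},\dots$ of arrows, all independent and uniform in $\cA$. Only the top entry of a stack is visible. If the visible arrows contain a cycle, we may \emph{pop} it by removing its entries. The set of entries removed by one pop is a \emph{piece}. Distinct visible cycles are disjoint, so a visible cycle stays visible until it is popped.

For a finite set $\La$ we use the following facts, due to Wilson \cite{Wilson}; see also \cite[Section 4.1]{LyonsPeres}.

\begin{itemize}
\item[(W1)] Almost surely, every maximal sequence of pops inside $\La$ is finite and removes the same pieces. The arrows left visible form a uniformly distributed forest $\om^\La$ on $\La$.
\item[(W2)] Run the killed walk on $\La$ from $s$, using the next stack entry at each visit to a vertex. Its loop erasure is the path from $s$ in $\om^\La$. The number of its returns to $s$ is the number of entries popped at $s$.
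\end{itemize}

For arbitrary $V$, let $\cH(V)$ be the set of pieces that can be removed by a finite sequence of pops inside $V$. By (W1), these pieces are disjoint, and they occupy an initial segment of each stack. Let $n_V(s)$ be the length of that segment at $s$; it is $0$ if $s\notin V$. Dead arrows are never popped. Thus $n_V(s)$ is at most the number of entries above the first dead arrow, which has mean $D/\delta$. Define
\begin{align}
\om^V_s=a_{s,n_V(s)+1}\qquad(s\in V).
\end{align}
As finite sets $\La$ increase to $V$, each $\om^\La_s$ is eventually equal to $\om^V_s$. By (W2), the probability that $s$ has depth greater than $k$ in $\om^\La$ is at most $(D/M)^k$. This bound passes to the limit, so $\om^V$ is almost surely a forest.

A \emph{parent} of a piece $c$ is a piece with an entry above one of the entries of $c$. Let $S(c)$ be the set of vertices of $c$ and of all its ancestors. This set is finite, and
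\begin{align}\label{eqn:support}
c\in\cH(V)\quad\Longleftrightarrow\quad S(c)\subseteq V\qquad(c\in\cH(\G)).
\end{align}

\subsection{The toppling lemma}\label{sec:topple}

For a bounded function $n$ on $V$, put
\[
(f_Vn)_s=Mn_s-\sum_{u:\,su\in V}g_un_{su}.
\]
We read $v\in\Z^V$ as the heights of a sandpile. Toppling $t$ subtracts $f_V1_t$. This removes $M$ grains from $t$ and passes on at most $D$ of them, so the sandpile is dissipative.

Normal forms modulo toppling are picked out by Dhar's burning test \cite{Dhar}. Given $v\in\cA^V$, put $A_0=\emptyset$ and
\begin{align}
A_{k+1}=\{s\in V: v_s\geq N_k(s)\},\qquad N_k(s)=\sum_{u:\,su\in V\setminus A_k}g_u.
\end{align}
The sets $A_k$ increase. We call $v$ \emph{recurrent} if their union is $V$. The following lemma is classical for finite $V$ \cite{Dhar,MajumdarDhar}.

\begin{lemma}[Toppling lemma]\label{lem:topple}
Let $V\subseteq\G$.
\begin{enumerate}
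\item There is a bijection $\om\mapsto v(\om)$ from the forests on $V$ to the recurrent configurations on $V$. It commutes with translations. The height $v(\om)_s$ depends only on $\om_s$, the set of $u\in\supp g$ with $su\in V$, and the depths of these vertices $su$.
\item If $v$ and $v'$ are recurrent and $v-v'=f_Vn$ with $n\in\Z^V$ bounded, then $v=v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N_{-1}(s)=M$. Then $s\in A_{k+1}\setminus A_k$ if and only if
\[
N_k(s)\leq v_s<N_{k-1}(s).
\]
For $k=0$, the number of such heights is the number of arrows at $s$ that exit $V$. For $k\geq1$, it is the number of arrows at $s$ with head in $A_k\setminus A_{k-1}$. Match the heights with these arrows in increasing order. This sends a recurrent configuration to a forest in which $A_k$ is the set of vertices of depth at most $k$.

Conversely, given a forest, define $A_k$ by depth and read the heights from the same matching. By induction on $k$, the burning test for these heights produces the sets $A_k$. This proves (1).

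For (2), suppose that $n\neq0$. After exchanging $v$ and $v'$ if necessary, $m=\max n\geq1$. Let $H=\{n=m\}$. For $s\in H$, put $k_s=\sum_{u:\,su\in H}g_u$. Then
\begin{align}
(f_Vn)_s\geq Mm-D(m-1)-k_s\geq M-k_s.
\end{align}
Hence $v'_s\leq M-1-(M-k_s)<k_s$. By induction, no set $A_k$ in the burning test for $v'$ meets $H$. This contradicts the recurrence of $v'$.
\end{proof}

\begin{lemma}\label{lem:forest}
The action $X_f$ is isomorphic to the shift action on the law of $\om^\G$.
\end{lemma}

\begin{proof}
The inverse $f^{-1}=\sum_{k\geq0}M^{-k-1}g^k$ lies in $\ell^1(\G)$. For bounded $v\in\Z^\G$, put $\pi(v)=f^{-1}v \bmod 1$. This is a point of $X_f$. Every $x\in X_f$ arises in this way: lift $x$ to $\tilde x\in[0,1)^\G$ and take $v=f\tilde x$. If $\pi(v)=\pi(v')$, then $v-v'=fn$ for a bounded integer function $n$. So, by Lemma \ref{lem:topple}, the map $\om\mapsto\pi(v(\om))$ is an equivariant Borel injection on forests. It remains to show that $x=\pi(v(\om^\G))$ has Haar distribution.

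Let $\La$ be finite. By the directed matrix-tree theorem, the number of forests on $\La$ is
\[
\det f_\La=|\Z^\La/f_\La\Z^\La|.
\]
By Lemma \ref{lem:topple}, the recurrent configurations therefore represent each class exactly once. By (W1), $x^\La=f_\La^{-1}v(\om^\La)\bmod1$ is uniform on the group $f_\La^{-1}\Z^\La/\Z^\La$. In particular, its law is invariant under adding $f_\La^{-1}1_t$ for any $t\in\La$.

Now let $\La$ increase to $\G$. The path from each vertex eventually agrees with its path in $\om^\G$, so $v(\om^\La)\to v(\om^\G)$ pointwise. The heights are bounded, and the entries of $f_\La^{-1}$ increase to those of $f^{-1}$. Thus $x^\La\to x$ pointwise, and the law of $x$ is invariant under adding each $\pi(1_t)$. These points generate a dense subgroup of $X_f$, as one sees by truncating $v$ in $\pi(v)$. Hence the law of $x$ is Haar measure.
\end{proof}

\section{Dissipative Laplacians and Bernoulli shifts}\label{sec:main}

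The goal of this section is to prove Theorem \ref{thrm:main}. We first find independent bits inside the forest. We then show that a sparse set of vertices can be removed from the forest with the help of only a few such bits.

\subsection{Enclosed vertices}

Call $s\in V$ \emph{enclosed} in $\om^V$ if
\begin{enumerate}
\item $\om^V_s$ is live, and
\item for every $u\in\supp g$, the vertex $su$ lies in $V$ and $\om^V_{su}$ is dead.
\end{enumerate}
Let $E(V)$ be the set of enclosed vertices. It is determined by $V$ and the positions of the dead arrows. The \emph{reduced forest} $\bar\om^V$ is obtained from $\om^V$ by replacing the arrow at each enclosed vertex with a symbol $*$.

\begin{lemma}\label{lem:enclosed}
Let $V\subseteq V'\subseteq\G$.
\begin{enumerate}
\item Given $\bar\om^V$, the arrows of $\om^V$ on $E(V)$ are independent and uniform among the $D$ live symbols.
\item No piece of $\cH(V')\setminus\cH(V)$ passes through $E(V)$. Moreover, $E(V)\subseteq E(V')$, and $\om^V=\om^{V'}$ on $E(V)$.
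\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s\in V$ and a permutation of the live symbols. Consider the map that applies this permutation to the arrow at $s$ when $s$ is enclosed, and does nothing otherwise. It does not change the reduced forest. For each sufficiently large finite $\La\subseteq V$, it permutes the forests on $\La$, and so it preserves the law of $\om^\La$. It is a local map, so it also preserves the law of $\om^V$. The conditional law in (1) is therefore invariant under permutations of each coordinate, which proves (1).

The arrow at an enclosed vertex points to a dead arrow. A dead arrow is never popped, so neither arrow can ever lie on a cycle. This proves (2).
\end{proof}

\begin{lemma}\label{lem:split}
Let $\cZ$ be the factor generated by $\bar\om^\G$, and let $b=\Prob(e\in E(\G))\log D$. Then $X_f\cong\cZ\times B_b$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:comparison}, \ref{lem:forest} and \ref{lem:enclosed}, it is enough to show that $\cZ$ is free and ergodic. It is ergodic because it is a factor of the i.i.d.\ stacks.

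Fix $\gamma\neq e$ and $u\in\supp g$. For $s\in\G$, consider the event that the first arrows at $s$ and $\gamma su$ are dead, while the first arrow at $\gamma s$ has label $u$. This event has probability at least $M^{-3}$. When it occurs, none of these arrows is popped. So $\om^\G_s$ is dead and $\om^\G_{\gamma s}$ is live, and $\gamma$ does not fix $\bar\om^\G$. There are infinitely many $s$ for which these events involve disjoint sets of stacks. Almost surely one of them occurs.
\end{proof}

\subsection{The popping lemma}

Let $\epsilon>0$; its value will be chosen at the end of the proof. Let $Y$ be a copy of $B_\epsilon$, independent of the stacks. Choose a measure isomorphism $\ell\colon Y\to(0,1)$, and give $s\in\G$ the \emph{time} $\ell(s^{-1}y)$. The action on $Y$ is free, so the times are almost surely distinct. They define an invariant random total order on $\G$. For $0\leq t\leq1$, let $V_t$ be the set of vertices of time less than $t$. We abbreviate
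\[
\om^t=\om^{V_t},\qquad E_t=E(V_t),\qquad n(t)=\E\,n_{V_t}(e),\qquad b(t)=\Prob(e\in E_t)\log D.
\]

For $s\in\G$, let $P_s$ consist of the pieces $c\in\cH(\G)$ with $\max S(c)=s$. By \eqref{eqn:support}, these are the pieces that become poppable when $s$ is added to the set of earlier vertices. This is the decomposition of a heap of cycles into pyramids \cite{Viennot}. We record $P_s$ as the family of words that its entries form in the various stacks, forgetting how deep in the stacks they lie. Positions are measured relative to $s$, and $|P_s|$ denotes the total number of entries.

By the mass transport principle, for $t\leq t'$,
\begin{align}\label{eqn:mtp}
\E\big[1_{\{e\in V_{t'}\setminus V_t\}}|P_e|\big]=n(t')-n(t)\leq D/\delta.
\end{align}
In particular, every $P_s$ is almost surely finite, and $(P_s)$ is a process in the sense of Section \ref{sec:comparison}.

Given $Y$, let $q_s$ be the probability that the killed walk on $\{r:r\leq s\}$, started at $s$, never returns to $s$. The walk does not return if one of its first two arrows is dead. Hence
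\begin{align}\label{eqn:q}
Mq_s\geq\delta\,(1+D/M)\geq1+D/M.
\end{align}

\begin{lemma}[Popping lemma]\label{lem:pop}
Fix $t$. Given $Y$, the forest $\om^t$ and the variables $P_s$, $s\in V_t$, are independent. Every possible value $Q$ of $P_s$ has conditional probability $q_sM^{-|Q|}$.
\end{lemma}

\begin{proof}
Condition on $Y$, and first replace $V_t$ by a finite subset $\La=\{s_1<\dots<s_m\}$. Put $\La_i=\{s_1,\dots,s_i\}$, and let $P^\La_{s_i}$ record $\cH(\La_i)\setminus\cH(\La_{i-1})$.

A \emph{heap} on $\La_i$ is a family of finite words, one at each vertex of $\La_i$, that can be used up entirely by popping cycles. Let $\mathcal P_i$ be the set of heaps on $\La_i$ in which every cycle formed by first letters passes through $s_i$. This includes the empty heap. Since $\om^{\La_{i-1}}$ has no cycles, $P^\La_{s_i}\in\mathcal P_i$.

Conversely, take any $Q_i\in\mathcal P_i$ for $1\leq i\leq m$, and any forest $\om$ on $\La$. Suppose that the stacks begin with the concatenation $Q_1\cdots Q_m\om$. Let $\om_i$ be the configuration on $\La_i$ formed by the first letters of $Q_{i+1}\cdots Q_m\om$. We claim that every $\om_i$ is a forest.

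This holds for $i=m$. Assume it for $i$, and suppose that $\om_{i-1}$ contains a cycle. This cycle avoids $s_i$, so it is not formed by first letters of $Q_i$. It is therefore untouched when $Q_i$ is popped, and it is a cycle of $\om_i$. This contradiction proves the claim.

It follows that popping inside $\La_1,\La_2,\dots$ in turn removes exactly $Q_1,Q_2,\dots$ and leaves $\om$. Thus
\begin{align}
\Prob\big(P^\La_{s_i}=Q_i\text{ for all }i,\ \om^\La=\om\big)=M^{-|\La|}\prod_{i=1}^mM^{-|Q_i|}
\end{align}
for every element of a product set that carries the joint law. So the variables are independent, and
\[
\Prob(P^\La_{s_i}=Q)=\Prob(P^\La_{s_i}=\emptyset)\,M^{-|Q|}\qquad(Q\in\mathcal P_i).
\]
The heap $P^\La_{s_i}$ is empty exactly when nothing is popped at $s_i$ inside $\La_i$. By (W2), this is the event that the killed walk on $\La_i$ from $s_i$ does not return.

Finally, let $\La$ increase to $V_t$. By \eqref{eqn:support}, $P_s^\La$ consists of those pieces $c$ of $P_s$ with $S(c)\subseteq\La$. Since $P_s$ is finite, $P^\La_s=P_s$ eventually. Both assertions pass to the limit.
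\end{proof}

Define
\begin{align}
h(t)=\E\big[1_{\{e\in V_t\}}\log(Mq_e)\big].
\end{align}
By \eqref{eqn:q}, this function is increasing.

\begin{lemma}\label{lem:entropy}
The functions $n$ and $b$ are continuous on $[0,1]$, and $h(1)=h(f)$.
\end{lemma}

\begin{proof}
Only finitely many pieces pass through a given vertex $s$. Each of them enters $\cH(V_t)$ when $t$ passes the time of some vertex. For fixed $t_0$, almost surely no vertex has time $t_0$. So $n_{V_t}(e)$ and the indicator of $\{e\in E_t\}$ are almost surely constant for $t$ near $t_0$. Dominated convergence gives continuity.

Now expand
\[
-\log q_e=\sum_{j\geq1}\frac{(1-q_e)^j}{j}=\sum_\gamma\frac{M^{-k(\gamma)}}{j(\gamma)}.
\]
The last sum is over the non-trivial closed paths of arrows $\gamma$ that start at $e$ and have $e$ as their largest vertex. Here $k(\gamma)$ is the length of $\gamma$, and $j(\gamma)$ is its number of returns to $e$.

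Let every closed path of length $k$ send mass $M^{-k}/k$ from its starting point to its largest vertex. The vertex $e$ sends $\sum_k(g^k)_e/(kM^k)$. By rotating each closed path to start at a visit to its largest vertex, we see that $e$ receives $\sum_\gamma M^{-k(\gamma)}/j(\gamma)$. The mass transport principle now gives $\E\log(Mq_e)=h(f)$.
\end{proof}

\subsection{Removing a sparse set of vertices}

Let $\cX_t$ be the factor generated by $Y$ and the reduced forest $\bar\om^t$. It contains $Y$, and it is a factor of an i.i.d.\ field. So it is free and ergodic. At the two ends,
\begin{align}\label{eqn:ends}
\cX_0=Y,\qquad\cX_1\cong\cZ\times Y.
\end{align}
The second identity holds because $\om^\G$ depends only on the stacks.

\begin{lemma}\label{lem:exchange}
Let $0\leq t<t'\leq1$, and put
\begin{align}
\beta&=\big(t'-t+n(t')-n(t)\big)\log M,\\
\alpha&=\beta-\big(h(t')-h(t)\big)+b(t')-b(t).
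\end{align}
Then $\alpha\geq0$ and $\cX_{t'}\times B_\alpha\cong\cX_t\times B_\beta$.
\end{lemma}

\begin{proof}
Write $V=V_t$ and $V'=V_{t'}$. For $s\in V'$, let $w_s$ be the word
\[
w_s=\big(a_{s,i}:\ n_V(s)<i\leq n_{V'}(s)+1\big).
\]
Its last letter is $\om^{t'}_s$, and for $s\in V$ its first letter is $\om^t_s$. Let $\cW$ be the factor generated by $\cX_t$ and the words $w_s$ for $s\in V'\setminus E_t$. We will generate $\cW$ in two ways.

\emph{Starting from $\cX_t$.} Condition on $Y$ and on the entries $a_{s,i}$ with $s\in V$ and $i\leq n_V(s)+1$. The remaining entries are still independent and uniform. For finite $V$ this holds because popping reads the entries one at a time. In general it follows by exhaustion, since in each stack the set of entries read eventually stabilizes.

Begin with $\cH(V)$ removed. In round $0$, reveal the first arrow at every vertex of $V'\setminus V$. In each later round, pop all the visible cycles in $V'$ and reveal the arrows beneath them. By Lemma \ref{lem:enclosed}(2), these cycles avoid $E_t$, so we can find them without knowing the arrows on $E_t$. Every piece has finitely many ancestors, so the rounds remove exactly $\cH(V')\setminus\cH(V)$. Hence the rounds generate $\cW$ over $\cX_t$.

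In each round, the set of vertices at which an arrow is revealed is known beforehand. The new arrows are conditionally independent and uniform. The expected total number of arrows revealed at $e$ is $t'-t+n(t')-n(t)$. Lemma \ref{lem:comparison} gives
\[
\cW\cong\cX_t\times B_\beta.
\]

\emph{Starting from $\cX_{t'}$.} First adjoin the variables $P_r$ for $r\in V'\setminus V$. By Lemma \ref{lem:pop}, they are conditionally independent given $\cX_{t'}$. By the same lemma and \eqref{eqn:mtp}, the conditional entropy per vertex is
\begin{align}\label{eqn:heap_entropy}
\E\big[1_{\{e\in V'\setminus V\}}\big(|P_e|\log M-\log q_e\big)\big]=\beta-\big(h(t')-h(t)\big).
\end{align}

The set $E_t$ is now known. Indeed, for $s\in V$ the arrow $\om^t_s$ is dead exactly when $\om^{t'}_s$ is dead and none of these $P_r$ passes through $s$.

Next adjoin the arrows of $\om^{t'}$ on $E_{t'}\setminus E_t$. Given $Y$, the $P_r$ are independent of $\om^{t'}$. So, by Lemma \ref{lem:enclosed}(1), these arrows are conditionally independent and uniform among $D$ symbols. They contribute entropy $b(t')-b(t)$.

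The factor we have reached is $\cW$. To see this, note that $w_s$ is the concatenation of the words of the $P_r$ at $s$, in increasing order of $r\in V'\setminus V$, followed by $\om^{t'}_s$. We therefore know $w_s$ for every $s\in V'\setminus E_t$, and with it $\bar\om^t$.

Conversely, suppose that we know $\cW$. The last letters of the words give $\om^{t'}$ outside $E_t$. Since $E_t\subseteq E_{t'}$, this determines $\bar\om^{t'}$ and the arrows on $E_{t'}\setminus E_t$. Popping the words inside $\{s:s<r\}$ and inside $\{s:s\leq r\}$ recovers $P_r$ for each $r\in V'\setminus V$.

The two conditional entropies add up to $\alpha$, so $\alpha\geq0$. Lemma \ref{lem:comparison} gives $\cW\cong\cX_{t'}\times B_\alpha$.
\end{proof}

We can now pass from $\cX_1$ to $\cX_0$ in small steps, keeping a reserve of independent bits to pay for each one.

\begin{proof}[Proof of Theorem \ref{thrm:main}]
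Let $m=|\supp g|$ and $t_0=1-\frac1{2(m+1)}$, and define
\begin{align}
\kappa=\min\left\{(1-t_0)\log\Big(1+\frac DM\Big),\ \frac12\,\frac DM\Big(\frac\delta M\Big)^m\log D\right\}.
\end{align}
This number depends only on $f$, and it is positive because $D\geq2$. We claim that, whatever the value of $\epsilon$,
\begin{align}\label{eqn:reserve}
h(1)-h(t)+b(t)\geq\kappa\qquad(0\leq t\leq1).
\end{align}

Both $h(1)-h(t)$ and $b(t)$ are non-negative. If $t\leq t_0$, then \eqref{eqn:q} gives $h(1)-h(t)\geq\kappa$. If $t\geq t_0$, then with probability at least $1/2$ the set $V_t$ contains $e$ and all of $\supp g$. Independently, with probability $(D/M)(\delta/M)^m$, the first arrow at $e$ is live and the first arrows on $\supp g$ are dead. When both events occur, none of these arrows is popped and $e\in E_t$. So $b(t)\geq\kappa$, and \eqref{eqn:reserve} follows.

Take $\epsilon=\kappa/2$, and define the reserve
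\[
\rho(t)=h(1)-h(t)+b(t)-\epsilon\geq\kappa/2.
\]
Note that $\rho(1)=b-\epsilon$, with $b$ as in Lemma \ref{lem:split}. That lemma and \eqref{eqn:ends} give
\begin{align}\label{eqn:start}
X_f\cong\cZ\times B_b\cong\cZ\times B_\epsilon\times B_{b-\epsilon}\cong\cX_1\times B_{\rho(1)}.
\end{align}

For $t<t'$, the numbers in Lemma \ref{lem:exchange} satisfy
\[
\beta-\alpha=\rho(t)-\rho(t'),\qquad\alpha\leq\beta+b(t')-b(t).
\]
By the continuity in Lemma \ref{lem:entropy}, there is a finite subdivision of $[0,1]$ with $\alpha\leq\kappa/2$ on each of its intervals $[t,t']$. On such an interval $\alpha\leq\rho(t')$, and hence
\begin{align}
\cX_{t'}\times B_{\rho(t')}
&\cong\cX_{t'}\times B_\alpha\times B_{\rho(t')-\alpha}\\
&\cong\cX_t\times B_\beta\times B_{\rho(t')-\alpha}\\
&\cong\cX_t\times B_{\rho(t)}.
\end{align}
Composing these finitely many isomorphisms with \eqref{eqn:start}, we obtain
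\[
X_f\cong\cX_0\times B_{\rho(0)}=B_\epsilon\times B_{h(1)-\epsilon}\cong B_{h(f)}.\qedhere
\]
\end{proof}

\section{Coefficients of mixed sign}\label{sec:mixed}

We now turn to Theorem \ref{thrm:mixed}. Negative edges are removed by the usual double cover of a signed graph. A missing dominant coefficient is supplied by passing to a multiple, as in \cite{Thompson}. Both reductions use the following observation.

\begin{lemma}\label{lem:section}
Let $\phi\colon X\to X'$ be a continuous equivariant homomorphism of compact metrizable abelian groups, on which $\G$ acts by automorphisms. If $\phi$ has an equivariant Borel section $\sigma$, then $X\cong\ker\phi\times X'$ for the Haar measures.
\end{lemma}

\begin{proof}
The map $(z,y)\mapsto z+\sigma(y)$ is an equivariant Borel bijection. For each $y$, it carries Haar measure on $\ker\phi$ to the invariant measure on $\phi^{-1}(y)$. So it carries the product measure to Haar measure on $X$.
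\end{proof}

For $y\in\T^\G$, we write $\tilde y$ for its lift to $[0,1)^\G$.

\begin{proof}[Proof of Theorem \ref{thrm:mixed}]
(1) Let $g_+=\sum_u|g_u|u$ and $f_+=M-g_+$. Over the group $\hat\G=\G\times\{\pm1\}$, define
\[
\hat g=\sum_{u\in\supp g}|g_u|\,(u,\operatorname{sgn}g_u),\qquad\hat f=M-\hat g.
\]
Both $f_+$ and $\hat f$ are dissipative Laplacians of degree at least $2$.

The map $(\phi x)_s=x_{(s,1)}+x_{(s,-1)}$ is $\G$-equivariant and intertwines $\hat f$ with $f_+$. So it sends $X_{\hat f}$ into $X_{f_+}$. Its kernel consists of the antisymmetric points of $X_{\hat f}$, and these form a copy of $X_f$.

To construct a section, take $y\in X_{f_+}$. Let $v$ be the bounded integer function on $\hat\G$ with $v_{(s,1)}=(f_+\tilde y)_s$ and $v_{(s,-1)}=0$. Then $\phi\hat f^{-1}v=f_+^{-1}\phi v=\tilde y$. So $y\mapsto\hat f^{-1}v\bmod1$ is a $\G$-equivariant Borel section. By Lemma \ref{lem:section},
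\[
X_{\hat f}\cong X_f\times X_{f_+}
\]
as actions of $\G$.

By Theorem \ref{thrm:main}, $X_{f_+}\cong B_a$. The same theorem shows that $X_{\hat f}$ is a Bernoulli shift over $\hat\G$, so its restriction to $\G$ is $B_{2h(\hat f)}$. Finally, $2(\hat g^k)_{(e,1)}=(g_+^k)_e+(g^k)_e$, which gives $2h(\hat f)=a+h(f)$.

(2) Since $f$ is invertible in $\ell^1(\G)$, there is $r\in\Q\G$ with $\|rf-1\|_1<1$. Choose a positive integer $N$ with $Nr\in2\Z\G$, and put $p=Nr$. Then $pf$ is lopsided. Its coefficients are even, so its degree is either $0$ or at least $2$. In the first case $X_{pf}$ is a Bernoulli shift on a finite cyclic group, and in the second case (1) applies. Either way, $X_{pf}\times B_a\cong B_c$ for some finite $a$ and $c$.

The map $x\mapsto fx$ sends $X_{pf}$ to $X_p$ and has kernel $X_f$. It has the section $y\mapsto f^{-1}\tilde y\bmod1$. Thus $X_{pf}\cong X_f\times X_p$, and we take $Z=X_p\times B_a$.
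\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:amenable}]
We may assume that $X_f$ is not a point. By Theorem \ref{thrm:mixed}, it is a factor of a Bernoulli shift. Every $\gamma\neq e$ has infinite order and so acts as a mixing transformation. Its fixed set is therefore null, and the action is free. By Ornstein and Weiss \cite{OW}, a free factor of a Bernoulli shift over an amenable group is Bernoulli.
\end{proof}

\textit{Remark.} The corollary needs only that $X_f$ is a factor of some i.i.d.\ field. This weaker fact is elementary: Lemma \ref{lem:section}, applied to $f\colon\T^\G\to\T^\G$, gives $X_f\times\T^\G\cong\T^\G$. The content of Theorem \ref{thrm:mixed} is that the base can be taken to have finite entropy.

\section{Summary and examples}\label{sec:examples}

\subsection{Dissipative Laplacians}

Over a sofic group, the entropy of the base is an invariant of a Bernoulli shift \cite{BowenSofic}. Combining this with Theorem \ref{thrm:main} gives a complete classification.

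\begin{cor}
Let $\G$ be a countably infinite sofic group, and let $f,f'\in\Z\G$ be dissipative Laplacians of degree at least $2$. Then $X_f\cong X_{f'}$ if and only if $h(f)=h(f')$.
\end{cor}

By Lemmas \ref{lem:topple} and \ref{lem:forest}, Theorem \ref{thrm:main} also applies to two models from statistical mechanics. The massive spanning forest $\om^\G$ and the recurrent dissipative sandpile $v(\om^\G)$ are both Bernoulli, over every countably infinite group.

\emph{Example.} Let $\G=\langle t\rangle\cong\Z$ and $f=3-t-t^{-1}$. This is the toppling rule that Thompson associates with Sol. Here $X_f$ is a hyperbolic automorphism of $\T^2$, and we recover the classical fact that it is Bernoulli with entropy $\log\frac{3+\sqrt5}2$.

\emph{Example.} Let $f$ be the element \eqref{eqn:example} over the free group of rank two. Summing \eqref{eqn:h} with the Green function of the $4$-regular tree gives
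\[
X_f\cong B_h,\qquad h=\log\frac{35+13\sqrt{13}}{18}.
\]
Since $h$ is not the logarithm of an integer, no coding by independent uniform digits, of the kind found in \cite{LindSchmidt,LiLiu}, can be an isomorphism here.

\emph{Example.} Let $S$ be any finite generating set of $\G$ with $|S|\geq2$ and $e\notin S$, and let $f=|S|+1-\sum_{u\in S}u$. Then $X_f$ is Bernoulli. This includes infinite torsion groups, which have no non-trivial invariant partial order. It also includes groups with property (T), over which some free factors of Bernoulli shifts are not Bernoulli \cite{Popa}.

\subsection{Lopsided elements without the Bernoulli property}

Let $\G=\G_0\times\{1,k\}$, where $\G_0$ is infinite and $k$ has order two. Take $f=3+2k$, which is lopsided of degree $2$. Subtracting the equations
\[
3x_s+2x_{sk}=0,\qquad 2x_s+3x_{sk}=0
\]
gives $x_s=x_{sk}$. So $X_f$ is $(\Z/5\Z)^{\G_0}$, with $k$ acting trivially. A non-trivial Bernoulli shift is free, so $X_f$ is not Bernoulli. Thus the sign condition in Theorem \ref{thrm:main} is needed, and so is an auxiliary factor in Theorem \ref{thrm:mixed}. We know of no such example over a torsion-free group.

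\end{document}
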